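# Conway Mutants, Cables, and the Knot Floer Complex

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the knot Floer complexes of Conway mutant knots agree up to acyclic summands. It follows that $\tau$, $\varepsilon$, $\Upsilon$, $\nu^+$, the correction terms of surgeries, and $\tau$ of every satellite of a knot are unchanged when the knot is mutated.

## 1. Introduction

Ozsváth and Szabó [OS1] and Rasmussen [Ra] associate a bigraded chain complex to a knot $K\subset S^3$. We work with the version $C(K)$ that is free and finitely generated over $R=\mathbb F[U,V]$, where $\mathbb F$ is the field with two elements. It carries the same information as $CFK^\infty(K)$, and setting $U=V=0$ gives $\widehat{HFK}(K)$.

After inverting $U$ and $V$, the homology of $C(K)$ has rank one. A complex is *acyclic* if its homology vanishes after this inversion. A grading-preserving chain map is *local* if it becomes a quasi-isomorphism, and two complexes are *locally equivalent* if there are local maps both ways. The local equivalence class of $C(K)$ is a concordance invariant. It determines $\tau$ [OS2], $\varepsilon$ [Ho1], $\Upsilon$ [OSS], $\nu^+$ and the integers $V_i$ (see [Ho3]), and the homomorphisms $\varphi_j$ [DHST].

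Petkova [Pe] proved that the complex of a thin knot is a sum of one staircase and some acyclic squares, determined by $\tau$ and the Alexander polynomial. She used this to compute $\tau$ of its cables. For a $\sigma$-thin knot, the answers depend only on the signature and the Alexander polynomial, neither of which detects mutation. In general the complex does detect mutation [OS3]. We show that only its acyclic part can do so.

Recall the definition. Let $B\subset S^3$ be a round ball with boundary $S$, and suppose $K$ meets $S$ transversely in the four vertices of a regular tetrahedron. Write $K=T\cup X$ with $T=K\cap B$. A *mutation* replaces $T$ by its image under the rotation by $\pi$ about a line through the midpoints of two opposite edges. Knots related by isotopies and mutations are *mutants*.

Mutants need not be concordant [KL, HKL, Pi]. On the other hand, Zibrowius [Zi] proved the conjecture of Baldwin and Levine [BL] that relatively $\delta$-graded $\widehat{HFK}$ is a mutation invariant. Kotelskiy, Watson and Zibrowius [KWZ] proved that the Rasmussen invariant is one too. To our knowledge, the corresponding question for the concordance invariants of knot Floer homology has been open, even for $\tau$.

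**Theorem 1.** *If $K$ and $K'$ are mutants, then $C(K)$ and $C(K')$ are locally equivalent. Further, there are decompositions*
$$C(K)\simeq C_0\oplus A,\qquad C(K')\simeq C_0\oplus A',$$
*with $A$ and $A'$ acyclic.*

We prove Theorem 1 using Zemke's link cobordism maps [Z1, Z2]. A tangle closes up to a theta graph, whose third edge filters the complex of the knot formed by the other two. Rotating the tangle does not change the graph. We show that a filtered local map which is compatible with conjugation yields a local map between the mutants. The identity is compatible with conjugation up to the Sarkar map $1+\Phi\Psi$, and a trace formula removes this error on the summand that is not acyclic. Conjugation symmetry was used earlier to study mutation in [Zi], and to study genus one mutation in [HRW].

**Corollary 2.** *The invariants $\tau$, $\varepsilon$, $\Upsilon$, $\nu^+$, $V_i$ and $\varphi_j$ are unchanged by mutation. So are the correction terms of $S^3_r(K)$, for every rational $r\neq0$.*

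**Corollary 3.** *If $K$ and $K'$ are mutants, then $\tau(P(K))=\tau(P(K'))$ for every pattern $P$. If $P$ has nonzero winding number, then $C(P(K))$ and $C(P(K'))$ are locally equivalent. In particular this holds for all cables.*

For $\tau$ alone there is a second, elementary proof, which applies to other invariants as well.

**Proposition 4.** *Let $\rho$ be a homomorphism from the smooth concordance group to $\mathbb Z$ that satisfies $|\rho|\le g_4$ and does not depend on the orientation of the knot. Then $\rho$ is unchanged by mutation.*

## 2. Preliminaries on link Floer homology

All links lie in disjoint unions of $3$-spheres, and all cobordisms between these have $H^2=0$. We therefore omit $\mathrm{Spin}^c$ structures.

Call a set $\mathbf p$ of points on a Heegaard diagram $(\Sigma,\boldsymbol\alpha,\boldsymbol\beta)$ *complete* if it has one point in each component of $\Sigma\setminus\boldsymbol\alpha$ and of $\Sigma\setminus\boldsymbol\beta$. A complete set defines a grading by
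$$gr_{\mathbf p}(x)-gr_{\mathbf p}(x')=\mu(\phi)-2n_{\mathbf p}(\phi),\qquad \phi\in\pi_2(x,x'). \tag{1}$$
We normalize it so that the top degree of $\widehat{HF}(\Sigma,\boldsymbol\alpha,\boldsymbol\beta,\mathbf p)$ is $0$. Diagrams are always admissible. A periodic domain has the same total multiplicity on any two complete sets, so admissibility for one implies it for all.

For a link $L$ with basepoints $\mathbf w,\mathbf z$, let $C(L)$ be the complex over $R$ in which a disk has weight $U^{n_{\mathbf w}}V^{n_{\mathbf z}}$. In the bigrading $(gr_{\mathbf w},gr_{\mathbf z})$, the degrees of $U$, $V$ and $\partial$ are $(-2,0)$, $(0,-2)$ and $(-1,-1)$.

Suppose each component $L_i$ has just two basepoints $w_i,z_i$. Then there is a finer complex $(\widetilde C(L),\tilde\partial)$ with variables $U_i,V_i$, which gives $C(L)$ on setting $U_i=U$ and $V_i=V$. The formal derivatives of $\tilde\partial$ with respect to $U_i$ and $V_i$ induce chain maps $\Phi_i$ and $\Psi_i$ on $C(L)$. Up to homotopy, these commute and square to zero, as one sees from the quadratic terms in the Taylor expansion of $\tilde\partial^2=0$. Differentiating $\partial f=f\partial$ shows that every $R$-linear chain map commutes up to homotopy with $\Phi=\sum\Phi_i$ and $\Psi=\sum\Psi_i$.

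If such a link has two components and linking number zero, its Alexander gradings $A_1,A_2$ are integers. In that case, replacing $w_i$ by $z_i$ in a complete set subtracts $2A_i$ from the grading [OS4, §8].

A *decorated* link cobordism is an oriented surface cut by arcs into a part containing $\mathbf w$ and a part containing $\mathbf z$, with one endpoint of an arc between any two consecutive basepoints. We use the following facts. In (F2) and (F4), each link component has two basepoints.

**(F1)** A decorated cobordism induces a homogeneous $R$-linear chain map. This map is well defined up to homotopy and respects composition [Z1, Theorems A and B], [Z4].

**(F2)** The map $\Phi_i$ is induced by the product cobordism whose $i$th annulus has two arcs, each cutting off a half-disk around a copy of $w_i$. The same holds for $\Psi_i$ and $z_i$ [Z2]. Two vertical arcs with a full twist induce $1+\Phi_i\Psi_i$ [Sa], [Z3].

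**(F3)** Suppose three decorations agree outside a disk and meet it in three parallel arcs, in the three positions related by rotation through $\pi/3$. Then their maps sum to zero up to homotopy [Z2, Lemma 1.4].

**(F4)** Conjugation, followed by a half twist along every component, gives a homotopy equivalence $\iota$ of $\widetilde C(L)$, and hence of $C(L)$ [HM], [Z2]. It exchanges $U_i$ with $V_i$, and exchanges the roles of $w_i$ and $z_i$ in the gradings. If $F$ is a cobordism map, then $\iota F\iota^{-1}$ and $\iota^{-1}F\iota$ are induced by the same surface, with its two parts exchanged and half twists added at the boundary [Z2, Theorem 1.3]. For a knot, $\iota^2\simeq1+\Phi\Psi$.

**(F5)** After setting $V=1$, a cobordism map depends only on the $4$-manifold and on a ribbon graph spine of the $\mathbf w$ part. The same holds for $U=1$ and the $\mathbf z$ part [Z1, Theorem C].

**(F6)** The complex of a knot does not depend on its orientation. Connected sum corresponds to tensor product, and mirroring to dualizing [OS1]. More precisely, reversing the orientation of $\Sigma$ gives the dual complex, negates the gradings, and transposes the maps of Heegaard moves. So the involution of the mirror is the transpose of $\iota$ or of $\iota^{-1}$ (see [HM], [Z2]). We will not need to know which.

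## 3. Pairs of pants

Consider a cobordism whose surface is a pair of pants. One end is a knot $L_0$, the other is a link $L_1\cup L_2$, and each $L_i$ has two basepoints. Call a decoration *hexagonal* if it consists of three arcs $a_{01},a_{12},a_{02}$, with $a_{ij}$ joining $L_i$ to $L_j$.

Let $\mathcal G$ be the group of homotopy classes of automorphisms of $C(L_1\cup L_2)$ generated by the four maps $1+\Phi_i\Psi_j$, $i,j\in\{1,2\}$. It is abelian, and every element squares to $1$. The next lemma follows the argument behind Zemke's connected sum formula [Z2].

**Lemma 5.** *If $F\colon C(L_1\cup L_2)\to C(L_0)$ comes from a hexagonal decoration, then $\iota F\simeq F\,\Xi\,\iota$ for some $\Xi\in\mathcal G$. If $G\colon C(L_0)\to C(L_1\cup L_2)$ does, then $G\iota\simeq\iota\,\Xi\,G$ for some $\Xi\in\mathcal G$.*

*Proof.* By (F4), it suffices to show that the maps of any two hexagonal decorations of one surface differ by an element of $\mathcal G$.

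A hexagonal decoration is determined by the spine of its $\mathbf w$ part, which is a tripod with ends $w_0,w_1,w_2$. Two tripods with the same cyclic order differ by a diffeomorphism fixing the boundary, hence by boundary twists. By (F2), a twist at $L_1$ or $L_2$ contributes a generator of $\mathcal G$. A twist at $L_0$ contributes $1+\Phi\Psi$. This commutes past the cobordism map and becomes
$$1+(\Phi_1+\Phi_2)(\Psi_1+\Psi_2)\simeq\prod_{i,j}(1+\Phi_i\Psi_j).$$

It remains to change the cyclic order. Take an arc that runs from $a_{01}$ across the $\mathbf w$ part to $a_{12}$, and then across the $\mathbf z$ part to $a_{02}$. Apply (F3) to a neighborhood of this arc. The decoration meets the boundary of the neighborhood in points $p_1,\dots,p_6$, in cyclic order. We number them so that they are joined, outside the neighborhood, to $L_1,L_1,L_0,L_2,L_2,L_0$. The three decorations are as follows.

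- The pairing $(p_1p_6)(p_2p_5)(p_3p_4)$ is the given decoration.
- The pairing $(p_2p_3)(p_1p_4)(p_5p_6)$ is hexagonal. The leg of its tripod ending at $w_1$ meets the path from $w_0$ to $w_2$ from the other side, so its cyclic order is opposite.
- The pairing $(p_1p_2)(p_3p_6)(p_4p_5)$ cuts off half-disks around $w_1$ and $z_2$. It is isotopic to the given decoration composed with those of $\Phi_1$ and $\Psi_2$.

Thus the first two maps differ by the factor $1+\Phi_1\Psi_2$. ∎

After setting $V=1$, the homology of the complex of a knot is $\mathbb F[U]$, with a generator $\xi^+$ in degree $0$. The same is true for a pair of knots in two separate spheres. For a two-component link in $S^3$, the complex $\widetilde C$ with $V_1=V_2=1$ is the complex of $S^3$ with two basepoints. It is homotopy equivalent to the complex with generators $\xi^+,\xi^-$ in degrees $0,-1$, and
$$\tilde\partial\xi^-=(U_1+U_2)\,\xi^+. \tag{2}$$
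Both generators become cycles when $U_1=U_2$.

**Lemma 6.** *With $V=1$, the map of a hexagonal decoration acts on homology as follows.*

1. *From a link to a knot in $S^3\times I$, it sends $\xi^+$ to $\xi^+$.*
2. *From a knot to a link in $S^3\times I$, it sends $\xi^+$ to $\xi^-$.*
3. *From $S^3$ to $S^3\sqcup S^3$ in a thrice-punctured $S^4$, it sends $\xi^+$ to $\xi^+$.*

*Before setting $V=1$, its degree is $(0,0)$ in cases 1 and 3, and $(-1,-1)$ in case 2.*

*Proof.* Tripods with the same ends in a simply connected $4$-manifold are isotopic. By (F5), we may therefore take the surface to be the standard one between unlinks. Cap off $L_2$ with a disk, and in case 3 also cap off its sphere with a ball. The result is a product annulus, which induces the identity of the complex $R$ of the unknot.

The cap sends $1$ to $\xi^+$ in case 1. In case 2 it sends $\xi^-$ to $1$ and $\xi^+$ to $0$. In case 3 it is the identity. This gives the three formulas. The degrees follow from these and from the same argument with $U=1$. ∎

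## 4. The complex of a theta graph

### 4.1. A filtration from a third set of basepoints

A *web* $\Gamma$ is an embedded trivalent graph with oriented edges colored $w,z,y$, such that every vertex is a source or a sink and meets all three colors. A *theta graph* is a web with two vertices. The $w$- and $z$-edges form a link $L(\Gamma)$. We orient it along the $z$-edges and against the $w$-edges.

A *diagram* for $\Gamma$ is a Heegaard diagram for its exterior, with one meridional suture for each edge [Ju]. We collapse the sutures to basepoints and place the sources on the $\alpha$ side. This gives three complete sets $\mathbf w,\mathbf z,\mathbf y$, and forgetting $\mathbf y$ leaves a diagram for $L(\Gamma)$. Floer complexes of such diagrams are studied in [AE] and [Ba].

We write $C(\Gamma)$ for $C(L(\Gamma))$, computed from a diagram for $\Gamma$, together with the function $\gamma=gr_{\mathbf y}$ on its generators. An $R$-linear map $f$ has *level $k$* if
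$$\gamma(x')\ge\gamma(x)+k\quad\text{whenever the generator $x'$ appears in $f(x)$.}$$
Levels add under composition. By (1), the differential has level $-1$. We give the generator of $R$ the value $\gamma=0$. Thus a map to $R$ has level $0$ exactly when it vanishes on generators with $\gamma>0$.

A movie of webs traces out a link cobordism. We decorate it by the traces of the vertices.

**Lemma 7.** *For any choice of diagrams, the maps induced by the following moves have homogeneous representatives of the stated levels.*

1. *An isotopy or a change of diagram has level $0$.*
2. *Oriented band surgery between two edges of color $c$ with distinct sources has level $0$ if $c\in\{w,z\}$, and level $-1$ if $c=y$.*
3. *The birth of a small planar theta graph has level $0$.*
4. *The death of such a graph has level $1$. So does a $3$-handle attached along a sphere separating two nonempty parts of the web.*

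*Proof.* We use the standard grading formula for triangles. Suppose $\boldsymbol\alpha'$ and $\boldsymbol\alpha$ are related by isotopies and handleslides in the complement of $\mathbf y$. Then an index zero class $\psi\in\pi_2(\Theta,x,x')$ satisfies
$$\gamma(x')=\gamma(x)+\gamma(\Theta)+2n_{\mathbf y}(\psi). \tag{3}$$
Holomorphic classes have $n_{\mathbf y}\geq0$. So counting triangles with a corner at $\Theta$ gives a map of level $\gamma(\Theta)$.

(1) Two diagrams for a web are related by Heegaard moves that avoid all basepoints [Ju, Proposition 2.15]. These are also Heegaard moves for the link. The associated maps, including those for changes of almost complex structure, are of three kinds: bijections of generators preserving $\gamma$, counts of index zero disks, and counts of index zero triangles with a corner at the top generator. Each has level $0$.

(2) Slide the two basepoints so that the band is attached between them and the sources. Take a sutured diagram for the exterior of the union of the web and the band. It has curves $\alpha_1,\dots,\alpha_{n-1}$ and $\beta_1,\dots,\beta_n$. Compressing along the $\alpha_i$ produces spheres, one of which has six basepoints.

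On this sphere choose curves $\alpha_n$ and $\alpha_n'$ that separate the two sources before and after the surgery. They meet in two points and cut out four bigons. Two opposite bigons each contain one basepoint of color $c$. The other two each contain one basepoint of each remaining color, and we arrange that all the compressions occurred in one of these two.

For $i<n$, let $\alpha'_i$ be a small translate of $\alpha_i$. Let $\Theta\in\mathbb T_{\alpha'}\cap\mathbb T_\alpha$ consist of the top intersection points for $i<n$, together with the initial corner of the bigons of color $c$. By (1), $\Theta$ has degree $-1$ for the color $c$ and degree $0$ for the other two colors.

If $c$ is $w$ or $z$, the triangle map with corner $\Theta$ is by definition Zemke's map for a band in the part of color $c$ [Z1, §6]. Here $\gamma(\Theta)=0$. If $c=y$, the link does not change, and $\alpha_n'$ is isotopic to $\alpha_n$ away from $\mathbf w\cup\mathbf z$. The triangle map is then the change of diagram map for the link, and $\gamma(\Theta)=-1$. In both cases (3) applies.

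(3), (4) For a $1$-handle joining two components, or for the dual $3$-handle, the diagrams differ by a tube carrying two new curves. These meet in points $t^+,t^-$. The $1$-handle map is $x\mapsto x\times t^+$. The $3$-handle map sends $x\times t^-$ to $x$ and $x\times t^+$ to $0$ [Z1, §5]. Since $\gamma(x\times t^+)=\gamma(x)$ and $\gamma(x\times t^-)=\gamma(x)-1$, the levels are $0$ and $1$.

A birth is a $0$-handle followed by such a $1$-handle, and a death is such a $3$-handle followed by a $4$-handle. The planar theta graph has a diagram with one generator, of degree $0$. So the $0$- and $4$-handle maps have level $0$. ∎

### 4.2. Fusing and splitting theta graphs

Choose three points $p_w,p_z,p_y\in D^2$. Suppose a union of two theta graphs meets a ball $D^2\times[-1,1]$ in two cones. One joins the points $(p_c,-1)$ to the sink of the first graph, at $(0,-\frac12)$. The other joins the source of the second graph, at $(0,\frac12)$, to the points $(p_c,1)$. Both legs ending over $p_c$ have color $c$. Replacing the cones by the three segments $p_c\times[-1,1]$ gives a single theta graph, which we call a *fusion*.

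Suppose instead that a sphere meets a theta graph $\theta\subset S^3$ transversely, once in each edge. Collapsing one side or the other to a vertex gives two theta graphs $\theta_+$ and $\theta_-$ in $S^3$. We call these its *factors*.

**Proposition 8.**

1. *If $\theta$ is a fusion of $\Gamma\subset S^3$, there is a map $F\colon C(\Gamma)\to C(\theta)$ of level $0$, induced by a hexagonal pair of pants in $S^3\times I$.*
2. *If $\theta$ has factors $\theta_\pm$, there is a map $G\colon C(\theta)\to C(\theta_+)\otimes_R C(\theta_-)$ of level $0$, induced by a hexagonal pair of pants in a thrice-punctured $S^4$.*

*Proof.* (1) Place the points $p_c$ on three distinct rays, so that each color lies in its own half-plane. In each half-plane, do the band surgery between the two legs. The result is $\theta$ together with a small planar theta graph, which we remove by a death. By Lemma 7, the composite has level $0+0-1+1=0$.

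The link undergoes two saddles and one death, and the surface it traces out is a pair of pants. The traces of the two vanishing vertices join to form an arc between the two components of $L(\Gamma)$. The other two vertices trace arcs from these components to $L(\theta)$. So the decoration is hexagonal.

(2) Run the same movie backwards, near a disk in the sphere that contains the three intersection points. It consists of a birth and three bands, and so has level $-1$. It ends with $\theta_+$ and $\theta_-$ on opposite sides of the sphere. Now attach a $3$-handle, which has level $1$. ∎

## 5. Endomorphisms and the Sarkar map

Let $D=C(\theta)$ for a theta graph $\theta\subset S^3$. Let $\mathcal D$ be the finite $\mathbb F$-algebra of homotopy classes of chain maps $D\to D$ of degree $(0,0)$. The classes with a representative of level $0$ form a unital subalgebra $\mathcal A$. Set
$$\mathcal A'=\iota\mathcal A\iota^{-1},\qquad s=\Phi\Psi\in\mathcal D.$$
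The element $s$ is central, and $s^2=0$. It commutes with $\iota$, since $\iota^2=1+s$.

The trace of $f\in\mathcal D$ over $R$ has degree $(0,0)$, so it lies in $\mathbb F$. By the Hopf trace formula, it is the scalar by which $f$ acts on homology after inverting $U$ and $V$. In particular, $\mathrm{tr}\colon\mathcal D\to\mathbb F$ is a ring homomorphism.

**Proposition 9.** *There is an $f\in\mathcal A$ with $\mathrm{tr}f=1$ and $f(1+s)\in\mathcal A'$.*

The proof uses the dual bimodule $\mathcal D^*=\mathrm{Hom}_{\mathbb F}(\mathcal D,\mathbb F)$. We write $\perp$ for annihilators in it.

**Lemma 10.** *There is a map of $\mathcal D$-bimodules $\kappa\colon\mathcal D^*\to\mathcal D$ such that*

1. *$\kappa(\mathrm{tr})=0$, and $\mathrm{tr}(\kappa u)=0$ for all $u$;*
2. *$\kappa(\mathcal A^\perp)\subset\mathcal A$ and $\kappa(\mathcal A'^\perp)\subset\mathcal A'$;*
3. *if $\kappa u$ is nilpotent, then $u(s)=0$.*

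*Proof.* Let $M$ be a free complex over $R$. As a vector space, $M[U^{-1},V^{-1}]$ is the sum of four subquotient complexes $M_{\pm\pm}$. The two signs record whether the exponents of $U$ and $V$ are nonnegative or negative, so that $M_{++}=M$. The differential has components
$$M_{--}\xrightarrow{\ \delta_V\ }M_{-+}\xrightarrow{\ \delta_U\ }M_{++}.$$
These are chain maps. On homology they are connecting homomorphisms, so $\kappa_M=\delta_U\delta_V$ is natural for $R$-linear chain maps. The component of $\partial^2=0$ from $M_{--}$ to $M_{++}$ shows that passing through $M_{+-}$ instead gives the same map on homology.

Take $M=E=\mathrm{End}_R(D)$. Let $\mathrm{Res}$ denote the coefficient of $U^{-1}V^{-1}$. The pairing $(u,f)\mapsto\mathrm{Res}\,\mathrm{tr}(uf)$ identifies $E_{--}$ with the graded dual of the complex $E$. Hence
$$\mathcal D=H_{0,0}(E),\qquad\mathcal D^*=H_{2,2}(E_{--}).$$
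Define $\kappa=\kappa_E$. It is a bimodule map, by naturality for left and right multiplication by chain maps.

(1) The functional $\mathrm{tr}$ is represented by $U^{-1}V^{-1}\mathrm{id}$. This is a cycle in $E[U^{-1},V^{-1}]$, so $\kappa$ kills it. The image of $\delta_U$ vanishes in homology after inverting $U$, so it has trace zero.

(2) For each $k$, consider the elements of $E$ that have degree $(k,k)$ and level $k$. Since $\partial$ has level $-1$, these form a subcomplex, and $\mathcal A$ is the image of its homology in degree $(0,0)$. So each $u\in\mathcal A^\perp$ has a representative in $E_{--}$ that annihilates this subcomplex.

The subcomplex is spanned by matrices with a single monomial entry. It follows that every nonzero entry of $u$ strictly increases $\gamma$. By (1), differences of $\gamma$ and of $gr_{\mathbf w}$ agree modulo $2$. Since $u$ has even degree, it has level $2$. Each of $\delta_U,\delta_V$ lowers the level by at most one, so $\kappa u$ has level $0$.

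Conjugation by $\iota$ preserves the pairing on homology. It commutes with $\kappa$, since $\kappa$ is symmetric in $U$ and $V$. This gives the claim for $\mathcal A'$.

(3) Choose a representative $u\in E_{--}$, and define
$$t\colon D\to D,\qquad t(x)=\delta_U\delta_V\big(u(x)_{--}\big).$$
This is an $\mathbb F$-linear chain map of degree $(0,0)$, and it vanishes in all but finitely many degrees. Evaluation at a cycle of $D$ is an $R$-linear chain map $E\to D$. So by naturality, $t$ and $\kappa u$ induce the same map on $H_*(D)$. If $\kappa u$ is nilpotent, the Hopf trace formula gives $\mathrm{tr}_{\mathbb F}(t)=0$.

We now compute this trace directly. Write $\partial=\sum U^iV^jP_{ij}$ and $u=\sum U^{-a}V^{-b}N_{ab}$, with matrices $P_{ij},N_{ab}$ over $\mathbb F$. A product $P_{i'j'}P_{ij}N_{ab}$ contributes to the diagonal block of $t$ at the monomial $U^mV^n$ exactly when
$$a=i+i',\qquad b=j+j',\qquad 0\le m<i',\qquad j'\le n<j'+j.$$
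There are $i'j$ such monomials. Therefore
$$\mathrm{tr}_{\mathbb F}(t)=\sum i'j\ \mathrm{tr}\big(P_{i'j'}P_{ij}N_{i+i',\,j+j'}\big)=\mathrm{Res}\,\mathrm{tr}(\Phi\Psi u)=u(s).\qquad∎$$

**Note:** The last identity is a form of the Cardy formula (compare [PV]). The computation follows Tate's description of residues as traces [Ta].

*Proof of Proposition 9.* Suppose there is no such $f$. Then $\mathrm{tr}$ vanishes on $\mathcal A\cap\mathcal A'(1+s)$, so we can write
$$\mathrm{tr}=u+v,\qquad u\in\mathcal A^\perp,\quad v\in\big(\mathcal A'(1+s)\big)^\perp.$$
Let $\mathcal B=\mathcal A\cap\mathcal A'$. Since $1$ is a sum of primitive idempotents of $\mathcal B$, one of them, $e$, has trace $1$. Then $e\cdot\mathrm{tr}\cdot e=\mathrm{tr}$, and both annihilators are $\mathcal B$-bimodules. So we may replace $u$ and $v$ by $eue$ and $eve$.

By Lemma 10(1), $\kappa u=\kappa v$. Call this element $b$. It satisfies $b=ebe$ and $\mathrm{tr}\,b=0$. Since $v\cdot(1+s)\in\mathcal A'^\perp$, Lemma 10(2) gives $b\in\mathcal A$ and $b(1+s)\in\mathcal A'$. As $(1+s)^2=1$, we get
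$$b^2=\big(b(1+s)\big)^2\in e\mathcal Be.$$
The ring $e\mathcal Be$ is finite and local, and $b^2$ is not a unit in it, having trace zero. So $b$ is nilpotent, and $v(s)=0$ by Lemma 10(3). But then
$$1=\mathrm{tr}(1)=u(1)+v(1+s)+v(s)=0,$$
a contradiction. ∎

## 6. The complex of the mutant

Let $K=T\cup X$. The strands of $T$ divide the four points of $K\cap S$ into two pairs. The strands of $X$ give a different pairing, since $K$ is connected. Let $h$ be the rotation that exchanges the two ends of each strand of $T$.

Set $T'=h(T)$, oriented to agree with $T$ along $S$, and let $K'=T'\cup X$. We construct a local map $C(K')\to C(K)$.

### 6.1. A link and its theta graph

In the double $S^3=B\cup_S(-B)$, let $L$ be the union of $T'\subset B$ and the reverse of $T\subset-B$. It has two components. Exchanging the balls and applying $h$ is an orientation-reversing symmetry that preserves each oriented component. So the linking number of $L$ is zero.

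Let $a,b\subset S$ be the two edges of the spherical tetrahedron that join the pairs of points connected by $X$. The rotation $h$ exchanges them. The ends of $a$ lie on different components of $L$, and $L$ crosses $S$ there in opposite directions. Number the components so that, at the ends of $a$, $L_1$ leaves $B$ and $L_2$ enters it.

Choose a thin disk $Q$ that crosses $S$ along a slight extension of $a$ and contains a short arc of each $L_i$. We make $L$ into a web $\Gamma$ as follows.

- On each of the two arcs, put a source in $B$ and a sink in $-B$.
- On $L_1$, color the short edge $z$ and the long edge $w$.
- On $L_2$, color the short edge $w$ and the long edge $z$.
- Add a $y$-edge in $Q$ parallel to each short edge, on the side away from $a$.

A four-pointed diagram for $L$ becomes a diagram for $\Gamma$ on placing $y_1$ next to $z_1$, and $y_2$ next to $w_2$. Fix such a diagram, and put
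$$\gamma_+=gr_{\{z_1,w_2\}}=gr_{\mathbf y},\qquad\gamma_-=gr_{\{w_1,z_2\}}.$$
Since the linking number is zero, $\gamma_+$, $\gamma_-$, $gr_{\mathbf w}$ and $gr_{\mathbf z}$ agree modulo $2$, and
$$\gamma_++\gamma_-=gr_{\mathbf w}+gr_{\mathbf z}. \tag{4}$$

Now fuse the sink on $L_1$ with the source on $L_2$, along the diagonal between them in $Q$. The colors appear in the order $w,y,z$ across both ends of the diagonal, so the fusion can be done within $Q$. After an isotopy in $Q$, the resulting graph $\theta$ is the band surgery of $L$ along $a$, together with the cocore of the band as its $y$-edge.

The sphere $S$ meets $\theta$ once in each edge, namely at the ends of $b$ and the midpoint of $a$. Let $\ell$ be the cone, in the ball complementary to $B$, on the midpoints of $a$ and $b$. The factor $\theta_+$ is $T'\cup a\cup b\cup\ell$, with its source on $a$. The factor $\theta_-$ is the mirror of $T\cup a\cup b\cup\ell$, with its source on $b$.

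The rotation $h$ exchanges $a$ and $b$, and it preserves $\ell$ and the pair of endpoints of each strand of $T$. Hence $\theta_-$ is the mirror of $\theta_+$ as a colored, oriented graph. Write $D=C(\theta_+)$. By (F6), we may take $C(\theta_-)=D^\vee$, with $\gamma(x^\vee)=-\gamma(x)$. Proposition 8 gives maps of level $0$,
$$C(L)\xrightarrow{\ F\ }C(\theta)\xrightarrow{\ G\ }D\otimes D^\vee,$$
where levels on $C(L)$ are measured by $\gamma_+$.

### 6.2. Two functionals

**Lemma 11.** *There is a chain map $\phi\colon C(L)\to R$ of degree $(0,0)$ that has level $0$ for both $\gamma_+$ and $\gamma_-$, and that sends $\xi^+$ to $1$ when $V=1$.*

*Proof.* For a chain map $f\colon D\to D$ of degree $(0,0)$, define $\lambda_f\colon D\otimes D^\vee\to R$ by $\lambda_f(x\otimes\eta)=\eta(f(x))$. If $f$ has level $0$, so does $\lambda_f$. When $V=1$, the cycle $\sum x\otimes x^\vee$ represents $\xi^+$, so $\lambda_f(\xi^+)=\mathrm{tr}f$.

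Write a bar for composition with the automorphism of $R$ that exchanges $U$ and $V$. The maps $\Phi$ and $\Psi$ of $D^\vee$ are the transposes of those of $D$, so $\lambda_f\Phi_i\Psi_j\simeq\lambda_{fs}$ for all $i,j$. By (F6), $\overline{\lambda_f\,\iota}$ is homotopic to $\lambda_{\iota^{-1}f\iota}$ or to $\lambda_{\iota f\iota}$, and $\iota f\iota\simeq\iota^{-1}f\iota(1+s)$. Together with Lemma 5, this gives an $m\in\{0,1\}$, independent of $f$, such that
$$\overline{\lambda_fG\,\iota}\simeq\lambda_{f'}G,\qquad\text{where } f'=\iota^{-1}f(1+s)^m\iota. \tag{5}$$

Take $f=1$ if $m=0$, and take $f$ from Proposition 9 if $m=1$. Then $\mathrm{tr}f=1$, and both $f$ and $f'$ lie in $\mathcal A$. Choose representatives of level $0$, and set
$$\chi=\lambda_fGF,\qquad\chi'=\lambda_{f'}GF.$$
These have level $0$ for $\gamma_+$. By Lemma 6, they have degree $(0,0)$, and $\chi(\xi^+)=1$. By (5) and Lemma 5 applied to $F$, there is a $\Xi\in\mathcal G$ with
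$$\chi\,\Xi\simeq\overline{\chi'\iota^{-1}}. \tag{6}$$
The map $\iota^{-1}$ comes from a homogeneous map of $\widetilde C(L)$ that exchanges $\gamma_+$ and $\gamma_-$. So if $x'$ appears in $\iota^{-1}x$, then $\gamma_+(x')\geq\gamma_-(x)$. The right side of (6) therefore has level $0$ for $\gamma_-$.

Next we distribute $\Xi$ between the two sides. By (1), $\Psi_1$ and $\Phi_2$ have level $1$ for $\gamma_+$, while $\Phi_1$ and $\Psi_2$ have level $-1$. For $\gamma_-$ the roles are reversed. So $1+\Phi_1\Psi_2$ has level $0$ for $\gamma_-$, and the other three generators of $\mathcal G$ have level $0$ for $\gamma_+$. Factor $\Xi\simeq\Xi_+\Xi_-$ accordingly, and put
$$\phi_+=\chi\,\Xi_+,\qquad\phi_-=\overline{\chi'\iota^{-1}}\ \Xi_-.$$
Then $\phi_\pm$ has level $0$ for $\gamma_\pm$, and $\phi_+\simeq\phi_-$ by (6). Also $\phi_+(\xi^+)=1$. Indeed, $\xi^+$ is a cycle before $U_1$ and $U_2$ are identified, and differentiating $\tilde\partial\xi^+=0$ shows that each $\Phi_i\xi^+$ is a boundary.

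Finally, write $\phi_++\phi_-=k\partial$, where $k\colon C(L)\to R$ has degree $(1,1)$. If $k(x)\neq0$ for a generator $x$, then $gr_{\mathbf w}(x)\le-1$ and $gr_{\mathbf z}(x)\le-1$. By (4), either $\gamma_+(x)\le-1$ or $\gamma_-(x)\le-1$. Dividing the generators between these cases gives $k=k_++k_-$, with $k_\pm$ of level $1$ for $\gamma_\pm$. The map
$$\phi=\phi_++k_+\partial=\phi_-+k_-\partial$$
has the required properties. ∎

**Lemma 12.** *There is a chain map $\psi\colon C(L)\to R$ of degree $(1,1)$ that sends $\xi^-$ to $1$ when $V=1$.*

*Proof.* Let $\phi$ be as in Lemma 11, and let $x$ be a generator with $\phi(x)\neq0$. Its four gradings are even and nonpositive. By (4), there are nonnegative integers with
$$i_1+i_2=-\tfrac12gr_{\mathbf w}(x),\quad j_1+j_2=-\tfrac12gr_{\mathbf z}(x),\quad j_1+i_2=-\tfrac12\gamma_+(x),\quad i_1+j_2=-\tfrac12\gamma_-(x),$$
since this asks for a $2\times2$ matrix with given row and column sums of equal total. Set $\tilde\phi(x)=U_1^{i_1}V_1^{j_1}U_2^{i_2}V_2^{j_2}$, and let $\tilde\phi$ vanish on the other generators. Then
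$$\tilde\phi\colon\widetilde C(L)\to\mathbb F[U_1,V_1,U_2,V_2]$$
is a module map that lifts $\phi$ and preserves all four gradings.

Two monomials with the same four gradings are congruent modulo $U_1V_1+U_2V_2$. For each generator $x$, the polynomial $\tilde\phi\tilde\partial x$ is homogeneous. It has an even number of terms, because $\phi\partial x=0$. Hence
$$\tilde\phi\,\tilde\partial=(U_1V_1+U_2V_2)\,\tilde\psi$$
for a unique module map $\tilde\psi$. This map raises each grading by $1$, and $\tilde\psi\tilde\partial=0$.

Set $V_1=V_2=1$, and choose homogeneous chains $\xi^\pm$ satisfying (2). The element $\tilde\phi(\xi^+)$ has degree $0$ and specializes to $1$, so it equals $1$. Then (2) gives $\tilde\psi(\xi^-)=1$. We take $\psi$ to be the map that $\tilde\psi$ induces on $C(L)$. ∎

### 6.3. Proof of Theorem 1

Let $J=K'\#-K$, where $-K$ is the reversed mirror of $K$. We first find a pair of pants in $S^3\times I$ from $J$ to $L$.

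Let $B'$ be the ball containing $X$. Attaching $(B',X)\times I$ along the two copies of $(B',X)$ gives a cobordism from $(S^3,K')\sqcup-(S^3,K)$ to $(S^3,L)$. We may attach it in two stages. First attach $B_0\times I$, for a small ball $B_0\subset B'$ centered on $X$. This produces $(S^3,J)$. Since $B'\setminus B_0$ is a collar, the second stage is a copy of $S^3\times I$. Its surface is abstractly $J\times I$ with one oriented band, coming from the strand of $X$ that misses $B_0$. So it is a pair of pants.

Give this surface a hexagonal decoration, and let $H\colon C(J)\to C(L)$ be its map. By Lemmas 6 and 12, $\psi H\colon C(J)\to R$ has degree $(0,0)$ and sends $\xi^+$ to $1$. It is therefore local. By (F6), $C(J)\simeq C(K')\otimes C(K)^\vee$, so we obtain a local map $C(K')\to C(K)$. Exchanging $T$ and $T'$ gives one in the other direction.

There are two other rotations to consider. Let $h'$ be the one exchanging the ends of each strand of $X$. As an unoriented knot, $h'(T)\cup X$ is isotopic to $T\cup h'(X)$. The argument above, with $X$ in place of $T$, shows that this mutation also preserves the local equivalence class. The third rotation is $h'h$, and its mutation is a composite of mutations of these two kinds. This proves the first statement.

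For the second, we argue as in [HHL]. Let $p\colon C(K)\to C(K')$ and $q\colon C(K')\to C(K)$ be local maps. There are finitely many endomorphisms of degree $(0,0)$, so for some $n\ge1$ both $(qp)^n$ and $(pq)^n$ are idempotent. The map $p$ identifies their images, which we call $C_0$. Their kernels are complementary summands, and are acyclic because the idempotents are local. ∎

## 7. Proof of corollaries and of Proposition 4

*Proof of Corollary 2.* The listed invariants depend only on the local equivalence class [Ho3, DHST]. For coprime $p,q>0$ and $0\le i<p$, Ni and Wu [NW] show that $d(S^3_{p/q}(K),i)$ is the corresponding correction term for the unknot minus
$$2\max\{V_{\lfloor i/q\rfloor}(K),\,V_{\lfloor(p+q-1-i)/q\rfloor}(K)\}.$$
For negative slopes, apply this to the mirrors, which are also mutants. ∎

*Proof of Corollary 3.* By Theorem 1, $C(K\#-K')$ is locally equivalent to $R$. So $\varepsilon$ and $\nu^+$ vanish on $K\#-K'$ and on its mirror. Hom [Ho2] shows that $\varepsilon(K\#-K')=0$ implies $\tau(P(K))=\tau(P(K'))$ for every pattern $P$.

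Kim and Park [KP] show that patterns of nonzero winding number preserve the relation $\nu^+(K\#-K')=\nu^+(K'\#-K)=0$. This relation is the same as local equivalence [Ho3]. ∎

*Proof of Proposition 4.* Let $T'$ and $X'$ be the images of $T$ and $X$ under one of the three rotations, oriented to agree with $T$ and $X$ along $S$. Up to orientation, $T'\cup X'$ is $K$, and $T\cup X'$ is $K'=T'\cup X$.

Let $O$ be an octagon, and start with $(S,K\cap S)\times O$. Along four alternate sides, attach in cyclic order the products of an interval with the tangles $T,X,T',X'$ in their balls. The resulting $4$-manifold is $S^4$ with four balls removed. It contains a connected oriented surface made of four disks and eight bands, whose boundary consists of
$$T\cup X,\qquad-(T'\cup X),\qquad T'\cup X',\qquad-(T\cup X').$$
The surface has Euler characteristic $-4$ and four boundary circles, so it has genus one. Joining the four balls along arcs in the surface shows that the connected sum of these four knots has $g_4\le1$. Hence $|2\rho(K)-2\rho(K')|\le1$, and so $\rho(K)=\rho(K')$. ∎

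Taking $\rho$ to be half the Rasmussen invariant recovers its mutation invariance [KWZ].

## 8. An example

The pretzel knot $P(3,-3,5,-5,7)$ is ribbon, while its mutant $K=P(3,5,-3,-5,7)$ is not even topologically slice [HKL]. By Theorem 1, $C(K)$ is the sum of $R$ and an acyclic complex. By Corollary 3, every cable $K_{p,q}$ has the same local equivalence class as the torus knot $T_{p,q}$.

The same conclusions hold for the Conway knot, which is a mutant of the slice Kinoshita–Terasaka knot. These two knots have different bigraded $\widehat{HFK}$ [OS3], so the summands $A$ and $A'$ in Theorem 1 can differ.
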